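# A regularity theorem for giant clusters on arbitrary finite weighted graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous proved that in bond percolation on arbitrary finite weighted graphs, the time at which a giant cluster starts to form is asymptotically deterministic. We show that the total density of the giant clusters is asymptotically deterministic at every time. We also prove a regularity theorem: every weighted graph has a deterministic partition into boundedly many parts such that, at most times, each part meets essentially at most one giant cluster. Giant clusters are therefore unions of boundedly many cores of deterministic location and size. Away from the jumps of the limiting density, these results hold for all random-cluster models with $q\ge1$. We deduce a spectral criterion for uniqueness of the giant, and we settle Aldous's conjecture that uniqueness implies weak concentration.

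## 1. Introduction

Let $G=(V,E,w)$ be a finite graph with edge weights $w_e>0$, and let $q\ge 1$. For $t>0$, the random-cluster measure on $\{0,1\}^E$ is
$$\mathbb P_t(\omega)\ \propto\ q^{\#\text{clusters of }\omega}\prod_{e\text{ open}}(e^{tw_e}-1).$$
For $q=1$ this is the law at time $t$ of Aldous's process, in which edges open at independent exponential times of rates $w_e$.

Write $\|S\|=|S|/|V|$ for the density of $S\subseteq V$, and $K_1,K_2$ for the two largest clusters. A cluster $K$ is *$\alpha$-large* if $\|K\|\ge\alpha$. Let $\Gamma_\alpha$ be the union of the $\alpha$-large clusters, and put $\theta_\alpha(t)=\mathbb E_t\|\Gamma_\alpha\|$. For $q=1$, let $T(x)$ be the first time at which $\|K_1\|\ge x$.

### 1.1 Previous results

Aldous [1] considers $q=1$ and sequences of graphs with $\mathbb E_{t_1}\|K_1\|\to0$ and $\liminf\mathbb E_{t_2}\|K_1\|>0$. His theorem says that $T_n(\alpha_n)$ is asymptotically deterministic when $\alpha_n\to0$ sufficiently slowly. (His proof passes to a subsequence. This is necessary; see Section 7.) For later times he gives an example in which $\|K_1\|$ is not concentrated, and he conjectures that uniqueness of the giant implies concentration of $T_n(x)$ for fixed $x$.

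Two later results apply to general graphs, both for $q=1$.

- Hutchcroft's universal tightness theorem [14] determines $|K_1|$ up to a tight multiplicative factor on every weighted graph.
- Christoph, Morawski and Wigderson [6] locate a transition at $p=1/\lambda$ on unweighted graphs of spectral radius $\lambda$. The clusters they find have size $\Omega(\lambda)$, a linear bound only for dense graphs.

More is known under geometric hypotheses. For bounded-degree expanders, uniqueness is due to Alon, Benjamini and Stacey [2], and sharp thresholds to Benjamini, Boucheron, Lugosi and Rossignol [3]. Dense graphs are treated by Bollobás, Borgs, Chayes and Riordan [5]. For unweighted vertex-transitive graphs, Easo and Hutchcroft [9] characterise supercritical uniqueness, and Easo [7] characterises the existence of a threshold. Concentration and random-cluster analogues in the transitive setting are announced in [9]; see also [8].

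To my knowledge, no law of large numbers or structure theorem for the giant clusters was known on arbitrary graphs, even for $q=1$.

### 1.2 New results

For $P\subseteq V$ and a family $\mathcal P$ of disjoint subsets of $V$, define
$$L_\alpha(P)=\max_{K\ \alpha\text{-large}}\|P\cap K\|,\qquad D_\alpha(\mathcal P)=\sum_{P\in\mathcal P}\big(\|P\cap\Gamma_\alpha\|-L_\alpha(P)\big),$$
where an empty maximum is $0$. The *defect* $D_\alpha(\mathcal P)$ is the least density of a set whose removal leaves every $P\in\mathcal P$ meeting at most one of the large clusters.

A sequence $(G_n,q_n)$ with $|V_n|\to\infty$ and $q_n\ge1$ has *profile* $\theta$ if
$$\lim_{\alpha\downarrow0}\limsup_{n\to\infty}|\theta_{n,\alpha}(t)-\theta(t)|=0\qquad\text{for all }t>0 .$$
Every sequence has a subsequence with a profile. Indeed, $\theta_{n,\alpha}(t)$ is monotone in $t$ and in $\alpha$, so it suffices to apply Helly's theorem for $\alpha=1/2,1/3,\dots$ and diagonalise. Monotonicity also gives $\limsup_n\theta_{n,\alpha}(t)\le\theta(t)$.

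Call $t$ *regular* if $\theta(t-)=\theta(t)$. All but countably many $t$ are regular.

**Theorem 1.** *Let $(G_n,q_n)$ have profile $\theta$.*

**(i) Onset.** *Let $\tau=\inf\{t:\theta(t)>0\}$. If $\alpha_n\to0$ sufficiently slowly, then $\mathbb P_t(\|K_1\|\ge\alpha_n)\to0$ for all $t<\tau$. For each $t>\tau$ there is $c>0$ such that, for every sequence $\alpha_n\to0$ and all large $n$,*
$$\mathbb P_t(\|K_1\|<\alpha_n)\le e^{-c/\alpha_n}.$$

**(ii) Law of large numbers.** *If $t$ is regular, then*
$$\lim_{\alpha\downarrow0}\limsup_{n\to\infty}\mathbb E_t\big|\|\Gamma_\alpha\|-\theta(t)\big|=0 .$$
*If $q_n\equiv1$, this holds for every $t>0$.*

**(iii) Structure.** *Let $t$ be regular and $\varepsilon\in(0,1)$. There are $\alpha\in(0,\varepsilon)$, $M<\infty$, deterministic partitions $\mathcal Q_n$ of $V_n$ into at most $M$ parts, and deterministic numbers $m_n(P)$ such that, for all large $n$,*
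$$\mathbb E_tD_\alpha(\mathcal Q_n)\le\varepsilon,\qquad \mathbb E_t\sum_{P\in\mathcal Q_n}|L_\alpha(P)-m_n(P)|\le\varepsilon,\qquad\Big|\sum_{P\in\mathcal Q_n}m_n(P)-\theta(t)\Big|\le\varepsilon .$$

Under Aldous's hypothesis $\tau\in[t_1,t_2]$, and (i) with $q=1$ gives $T_n(\alpha_n)\to\tau$ in probability. This is his theorem.

The main improvements are (ii) and (iii). Part (ii) makes the whole growth curve deterministic, not only its starting point. Part (iii) says that each part $P$ contains a *core* of density about $m_n(P)$ lying in a single cluster. Up to a small error, every giant is a union of cores. So the sizes of the giants are random only through which cores are joined.

Theorem 1 follows from two statements about a single graph. The first is the central result of the paper.

**Theorem 2 (regularity).** *For all $\alpha,\delta,\varepsilon\in(0,1)$ there is $M=M(\alpha,\delta,\varepsilon)$ with the following property. For every finite weighted graph and every $q\ge1$, there is a deterministic partition $\mathcal Q$ of $V$ into at most $M$ parts such that*
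$$\mathbb E_tD_\alpha(\mathcal Q)\le\varepsilon+\theta_\alpha(t)-\theta_\alpha(e^{-\delta}t)\qquad\text{for all }t>0 .$$

The integral of $\theta_\alpha(t)-\theta_\alpha(e^{-\delta}t)$ against $dt/t$ is at most $\delta$. Taking $\delta=\varepsilon^2$, a single partition therefore has expected defect at most $2\varepsilon$ outside a set of times of logarithmic measure at most $\varepsilon$.

**Theorem 3 (concentration).** *Let $S\subseteq V$, $\alpha\in(0,1)$ and $F=\|S\cap\Gamma_\alpha\|$.*

*(a) For $q\ge1$, $\delta>0$ and $x\ge0$,*
$$\mathbb P_t\big(F\le\mathbb E_{e^{-\delta}t}F-x\big)\le e^{-\delta x/(2\alpha)},$$
$$\mathbb E_t|F-\mathbb E_tF|\le2\big(\theta_\alpha(t)-\theta_\alpha(e^{-\delta}t)\big)+4\alpha/\delta .$$

*(b) For $q=1$ and $1/|V|\le b\le\alpha$,*
$$\operatorname{Var}_tF\le2\big(\theta_b(t)-\theta_\alpha(t)\big)+4b/\alpha .$$

We give two applications. Let $\lambda_2$ be the second largest eigenvalue of the matrix $\big(\mathbb P_t(u\leftrightarrow v)/|V|\big)_{u,v\in V}$.

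**Corollary 4 (uniqueness criterion).** *Let $(G_n,q_n)$ have profile $\theta$, and let $t$ be regular. Then $\|K_2\|\to0$ in probability if and only if $\lambda_2\to0$. In that case $\|K_1\|\to\theta(t)$ in probability.*

*These conditions hold whenever $G_n$ has a weight-preserving transitive action of a finite group whose nontrivial irreducible representations all have dimension at least $d_n\to\infty$.*

The last statement covers all weighted Cayley graphs of nonabelian finite simple groups, for all $q\ge1$.

Aldous's conjecture [1, §3.4] concerns $q=1$. It assumes
$$\lim_{t\downarrow0}\limsup_n\mathbb E_t\|K_1\|=0,\qquad\lim_{t\to\infty}\liminf_n\mathbb E_t\|K_1\|=1,\qquad\sup_t\|K_2(t)\|\xrightarrow{\ p\ }0,\tag{1}$$
and asserts that $\operatorname{Var}T_n(x)\to0$ for each $x\in(0,1)$. He explains it as saying that the limit of $\|K_1(\cdot)\|$ cannot be both random and continuous. We prove that uniqueness does force a deterministic limit. The literal assertion holds except at levels where that limit has a plateau, and there it can fail.

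**Corollary 5.** *Let $q=1$ and $|V_n|\to\infty$.*

*(a) For any times $t_n$, if $\|K_2(t_n)\|\to0$ in probability, then $\operatorname{Var}\|K_1(t_n)\|\to0$.*

*(b) Assume (1). Along any subsequence with profile $\theta$, $T_n(x)$ converges in $L^2$ to a constant for every $x\in(0,1)$ such that $\theta^{-1}(x)$ has at most one point. This excludes only countably many $x$. Along the full sequence, $\int_0^1\min\{1,\operatorname{Var}T_n(x)\}\,dx\to0$.*

*(c) There are weighted trees satisfying (1) with $\liminf_n\operatorname{Var}T_n(1/2)>0$.*

**Idea of the proof of Theorem 2.** We must exclude several giants that are intermingled at random. Colour the large clusters of $\omega$ with distinct colours and sample about $\beta$ vertices. Section 4 shows that, for a suitable $\beta$, an *independent* configuration keeps differently coloured sample points apart with probability $e^{-o(\beta)}$. Section 5 deduces that small connected pieces of an independent configuration are nearly monochromatic. These pieces generate the partition.

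## 2. Preliminaries

Put $p_e=1-e^{-tw_e}$ and $\ell(p)=-\log(1-p)$. The ratio $\ell(p)/p$ is increasing and at least $1$. We use the following standard facts for $q\ge1$ [11, Chapters 2 and 3].

**(F1)** Increasing functions are positively correlated under $\mathbb P_t$. The conditional law given the states of a fixed set of edges is stochastically increasing in those states.

**(F2)** Given the states of any set of other edges, $e$ is open with probability in $(0,p_e]$.

**(F3)** For every function $f$,
$$\partial f(t):=t\frac{d}{dt}\mathbb E_tf=\sum_e\frac{\ell(p_e)}{p_e}\operatorname{Cov}_t(f,\omega_e).$$
In particular, $\mathbb P_t$ is stochastically increasing in $t$.

The first lemma is a version of the Hamming-distance inequality of Grimmett and Piza [12].

**Lemma 6.** *Let $f$ be increasing, and suppose that opening one edge increases $f$ by at most $\gamma$. For $0<s<t$ and $y\in\mathbb R$,*
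$$\mathbb P_t(f\le y)\le(s/t)^{(\mathbb E_sf-y)/\gamma}.$$

*Proof.* We may assume that the decreasing event $A=\{f\le y\}$ is nonempty. Let $|\omega|$ be the number of open edges. The function $|\omega|-f/\gamma$ is increasing. By (F1) and (F3), for $r\in[s,t]$,
$$r\frac d{dr}\mathbb P_r(A)\le\operatorname{Cov}_r(1_A,|\omega|)\le\frac1\gamma\operatorname{Cov}_r(1_A,f)\le\mathbb P_r(A)\,\frac{y-\mathbb E_sf}{\gamma}.$$
Divide by $r\mathbb P_r(A)$ and integrate. ∎

The second lemma is a standard tree-splitting argument. A similar one underlies [14].

**Lemma 7.** *Let $b\ge1/|V|$. Every cluster can be partitioned into pieces of density at most $2b$, all but at most one of density at least $b$, such that the pieces are contained in pairwise edge-disjoint connected open subgraphs.*

*Proof.* Take a rooted spanning tree and mark all its vertices. Repeat the following while the marked vertices have density at least $b$.

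Choose a deepest vertex $v$ whose subtree has marked density at least $b$. The marked vertices of this subtree fall into groups of density at most $b$: the vertex $v$ itself if it is marked, and one group for each child. Collect groups until the density first reaches $b$, and make their union a piece. Unmark this piece. Delete the child subtrees that were used, together with their edges to $v$. The deleted edges connect the piece.

At the end, any remaining marked vertices form a last piece, which is connected by the remaining tree. ∎

## 3. Proof of Theorem 3

(a) The function $F$ is increasing, and opening one edge increases it by at most $2\alpha$. Lemma 6 with $s=e^{-\delta}t$ gives the tail bound. Integrating that bound gives
$$\mathbb E_t|F-\mathbb E_tF|=2\mathbb E_t(\mathbb E_tF-F)_+\le2(\mathbb E_tF-\mathbb E_sF)+4\alpha/\delta .$$
Since $\|\Gamma_\alpha\setminus S\|$ is increasing, $\mathbb E_tF-\mathbb E_sF\le\theta_\alpha(t)-\theta_\alpha(s)$.

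(b) Split each $\alpha$-large cluster by Lemma 7. Pairs $(u,v)$ lying in a common piece make up a proportion at most $2b$ of $V^2$. The pieces of density below $b$ have total density at most $b/\alpha$, so pairs meeting such a piece make up a proportion at most $2b/\alpha$.

For every other pair in $\Gamma_\alpha^2$, the increasing events $\{u\in\Gamma_b\}$ and $\{v\in\Gamma_b\}$ occur on disjoint edge sets. By the BK inequality [4], such disjoint occurrence has probability at most $\mathbb P_t(u\in\Gamma_b)\mathbb P_t(v\in\Gamma_b)$. Summing over $u,v\in S$ gives
$$\mathbb E_tF^2\le(\mathbb E_t\|S\cap\Gamma_b\|)^2+4b/\alpha .$$
Finally, $(\mathbb E_t\|S\cap\Gamma_b\|)^2-(\mathbb E_tF)^2\le2(\theta_b(t)-\theta_\alpha(t))$. ∎

## 4. The key inequality

Fix $\alpha\in(0,1)$ and $t>0$. A *colouring* $\chi$ is a family of disjoint subsets of $V$, called colours. Some vertices may be uncoloured. Let $\chi(\omega)$ be the family of $\alpha$-large clusters of $\omega$.

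For $\beta>0$, let $\Xi$ be a Poisson process on $V$ with intensity $\beta/|V|$ at each vertex, independent of all configurations. Say that $(\Xi,\omega)$ *respects* $\chi$ if no two points of $\Xi$ lying in different colours are connected in $\omega$. For a deterministic colouring $\chi$, define
$$\Phi(\chi,\omega)=\mathbb P_\Xi\big((\Xi,\omega)\text{ respects }\chi\big),\qquad I_{\beta,t}(\chi)=-\log\mathbb E_t\Phi(\chi,\cdot).$$
The function $\Phi$ is decreasing in $\omega$. Also $\Phi\ge e^{-\beta}$, because $\Xi$ may be empty, and $\Phi(\chi(\omega),\omega)=1$.

We will compare $I_{\beta,t}$ with the derivative of the increasing function
$$H(\omega)=\|\Gamma_\alpha\|+\sum_{\text{all clusters }K}\|K\|^2\ \in[0,2].$$

**Proposition 8.** *Let $\beta_1=\alpha^{-2}$ and $\beta_{j+1}=\beta_j^2e^{\beta_j}$. Then*
$$\sum_{j\ge1}\frac1{\beta_j}\,\mathbb E_t\big[I_{\beta_j,t}(\chi(\omega))\big]\le5\,\partial H(t).$$

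*Proof.* Fix $\beta\ge\alpha^{-2}$. Enumerate the edges as $e_1,e_2,\dots$, and let $\mathcal F_i$ be generated by the states of the first $i$ edges. For each deterministic $\chi$, put
$$Z_i(\chi)=-\log\mathbb E_t[\Phi(\chi,\omega)\mid\mathcal F_i].$$
The notation $Z_i(\chi(\omega))$ means that $\chi(\omega)$ is substituted *after* the conditional expectation is taken. Since $Z_0=I_{\beta,t}$ and $Z_{|E|}(\chi(\omega))=0$,
$$\mathbb E_tI_{\beta,t}(\chi(\omega))=\sum_i\mathbb E_tX_i,\qquad X_i:=\mathbb E_t\big[Z_{i-1}(\chi(\omega))-Z_i(\chi(\omega))\mid\mathcal F_{i-1}\big].\tag{2}$$

**Step 1: one increment.** Fix $i$ and condition on $\mathcal F_{i-1}$. Let $p$ be the conditional probability that $e_i$ is open. By (F1) there is a coupling $\omega^0\le\omega^1$ of the conditional laws given that $e_i$ is closed and given that it is open. In Steps 1–3, $\mathbb E$ denotes expectation over this coupling. Put
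$$J=\mathbb E[H(\omega^1)-H(\omega^0)].$$
For deterministic $\chi$, define
$$a_0(\chi)=\mathbb E\Phi(\chi,\omega^0),\qquad a_1(\chi)=\mathbb E\Phi(\chi,\omega^1),\qquad a=(1-p)a_0+pa_1,\qquad d=a_0-a_1 .$$
Thus $d(\chi)$ is the probability that $(\Xi,\omega^0)$ respects $\chi$ and $(\Xi,\omega^1)$ does not. Let
$$g=\log(a_0/a)=\log(1+pd/a)\ge0 .$$

The difference $Z_{i-1}-Z_i$ equals $g$ if $e_i$ is closed, and $\log(a_1/a)$ if $e_i$ is open. By concavity of the logarithm, $p\log(a_1/a)\le-(1-p)g$ at every $\chi$. Therefore
$$X_i\le(1-p)\,\mathbb E\big[g(\chi(\omega^0))-g(\chi(\omega^1))\big].\tag{3}$$

**Step 2: the size of $g$.** Since $a\ge(1-p)a_0$, we have $g\le\ell(p)$.

The event defining $d(\chi)$ requires two points of $\Xi$ that are connected in $\omega^1$ but not in $\omega^0$. The expected number of such pairs is at most $\beta^2J$, so $d\le\beta^2J$. As $a\ge e^{-\beta}$, we also get $g\le p\beta^2e^\beta J$. Hence, for every $\chi$,
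$$g(\chi)\le\ell(p)\min\{1,\beta^2e^\beta J\}.\tag{4}$$

**Step 3: the variation of $g$.** Let $\xi^0\le\xi^1$ be any two fixed configurations. Write $\chi^0=\chi(\xi^0)$, $\chi^1=\chi(\xi^1)$ and $\Delta=H(\xi^1)-H(\xi^0)$. We claim that
$$g(\chi^0)-g(\chi^1)\le\min\{1,\beta\Delta\}\,g(\chi^0).\tag{5}$$
This is clear if $\beta\Delta\ge1$, because $g\ge0$.

Otherwise $\Delta<\alpha^2$. Then no two large clusters of $\xi^0$ are joined in $\xi^1$, since that would increase $H$ by at least $2\alpha^2$. So the restriction of $\chi^1$ to $U=\Gamma_\alpha(\xi^0)$ is exactly $\chi^0$. The set $W=\Gamma_\alpha(\xi^1)\setminus U$ of newly coloured vertices has density at most $\Delta$.

Respecting $\chi^1$ implies respecting $\chi^0$, so $a(\chi^1)\le a(\chi^0)$. When $\Xi$ has no point in $W$, respecting $\chi^1$ is equivalent to respecting $\chi^0$. Respecting $\chi^0$ depends on $\Xi$ only through its points in $U$, which are independent of its points in $W$. Therefore
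$$d(\chi^1)\ge e^{-\beta\Delta}d(\chi^0).$$
Since $\log(1+cz)\ge c\log(1+z)$ for $c\in[0,1]$ and $z\ge0$, we obtain $g(\chi^1)\ge e^{-\beta\Delta}g(\chi^0)$. This proves (5).

**Step 4: summing over scales.** Now write $P_i$ and $J_i$ for $p$ and $J$. These variables are $\mathcal F_{i-1}$-measurable and do not depend on $\beta$. Combine (3), (4) and (5), and apply Jensen's inequality to $\min\{1,\beta\Delta\}$:
$$X_i\le(1-P_i)\,\ell(P_i)\,\min\{1,\beta^2e^\beta J_i\}\,\min\{1,\beta J_i\}.$$

For every $J\ge0$,
$$\sum_j\beta_j^{-1}\min\{1,\beta_{j+1}J\}\min\{1,\beta_jJ\}\le5J .$$
Indeed, for $J>0$ the $j$th term is at most $J\min\{\beta_{j+1}J,\,1,\,1/(\beta_jJ)\}$, and $\beta_{j+1}\ge2\beta_j$. The terms with $\beta_{j+1}J\le1$ sum to at most $2J$, and so do the terms with $\beta_jJ\ge1$. At most one term remains.

By (2), it now suffices to prove
$$\sum_i\mathbb E_t\big[(1-P_i)\ell(P_i)J_i\big]\le\partial H(t).\tag{6}$$

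**Step 5: summing over edges.** We have $P_i(1-P_i)J_i=\operatorname{Cov}_t(H,\omega_{e_i}\mid\mathcal F_{i-1})$. By (F1), the functions $\mathbb E_t[H\mid\mathcal F_{i-1}]$ and $P_i$ are increasing, and hence positively correlated. The law of total covariance gives
$$\mathbb E_t[P_i(1-P_i)J_i]\le\operatorname{Cov}_t(H,\omega_{e_i}).$$
By (F2), $\ell(P_i)/P_i\le\ell(p_{e_i})/p_{e_i}$. Now (6) follows from (F3). ∎

## 5. Proof of Theorem 2

Let $1/\alpha\le\beta\le|V|$. For each configuration $\omega'$, split its $\alpha$-large clusters by Lemma 7 with $b=1/\beta$, using a fixed rule. Call the resulting family $\mathcal P(\omega')$. It partitions $\Gamma_\alpha(\omega')$ into at most $\beta+1/\alpha\le2\beta$ pieces.

Write $D_\alpha(\mathcal P,\omega)$ for the defect of a family $\mathcal P$ evaluated in the configuration $\omega$.

**Lemma 9.** *Fix a configuration $\omega$ and times $0<s<t$. If $\omega'$ has law $\mathbb P_s$, then*
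$$\mathbb E\big[D_\alpha(\mathcal P(\omega'),\omega)^2\big]\le\frac{30}{1-s/t}\cdot\frac{I_{\beta,t}(\chi(\omega))}{\beta}.$$

*Proof.* Let $\chi=\chi(\omega)$. Call a set $P$ *mixed* if it contains two points of $\Xi$ lying in different colours of $\chi$, and let $\pi_P$ be the probability of this event. Let $B(\Xi,\omega')$ be the number of mixed pieces in $\mathcal P(\omega')$.

For fixed $\Xi$, let $\kappa(\omega')$ be the least number of edges that must be closed for $(\Xi,\omega')$ to respect $\chi$. This function is increasing, and one edge changes it by at most $1$. The pieces are connected by disjoint edge sets, so $\kappa\ge B$. Lemma 6 with $y=0$ gives
$$\mathbb P_t(\kappa=0)\le(s/t)^{\mathbb E_sB(\Xi,\cdot)}=\prod_{\omega'}\Big((s/t)^{B(\Xi,\omega')}\Big)^{\mathbb P_s(\omega')}.$$
Average over $\Xi$ and apply Hölder's inequality with the weights $\mathbb P_s(\omega')$, which sum to $1$:
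$$e^{-I_{\beta,t}(\chi)}\le\prod_{\omega'}\Big(\mathbb E_\Xi(s/t)^{B(\Xi,\omega')}\Big)^{\mathbb P_s(\omega')}.$$
For fixed $\omega'$ the pieces are disjoint, so they are mixed independently. Thus $\mathbb E_\Xi(s/t)^B=\prod_P\big(1-(1-s/t)\pi_P\big)$, and
$$I_{\beta,t}(\chi)\ge(1-s/t)\,\mathbb E\sum_{P\in\mathcal P(\omega')}\pi_P.\tag{7}$$

Fix a piece $P$. Let $y_1\ge y_2\ge\cdots$ be the densities of its intersections with the colours, and let $y=\sum_iy_i\le2/\beta$. The contribution of $P$ to the defect is $y-y_1$. Considering only the event that the coloured part of $P$ receives exactly two points, we get
$$\pi_P\ge e^{-\beta y}\beta^2\sum_{i<j}y_iy_j\ge\frac{\beta^2}{2e^2}\,y(y-y_1)\ge\frac{\beta^2}{15}(y-y_1)^2 .$$
Cauchy–Schwarz over at most $2\beta$ pieces gives $D_\alpha(\mathcal P(\omega'),\omega)^2\le(30/\beta)\sum_P\pi_P$. Combine this with (7). ∎

*Proof of Theorem 2.* Let $\eta=\varepsilon/3$ and $m=\lceil1/\eta\rceil$. Choose an integer $k$ such that
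$$m\Big(\frac{600}{k\delta(1-e^{-\delta/2})}\Big)^{1/2}\le\eta.\tag{8}$$
Put $M_0=(2\beta_k+1)^m$ and $M=M_0^m$. If $|V|<\beta_k$, the partition into singletons has zero defect. So assume $|V|\ge\beta_k$.

**Claim.** For each $s>0$ there is a partition $\mathcal Q_s$ with at most $M_0$ parts such that
$$\mathbb E_tD_\alpha(\mathcal Q_s)\le2\eta+\theta_\alpha(t)-\theta_\alpha(s)\qquad\text{for all }t\ge e^\delta s.\tag{9}$$

Since $0\le H\le2$, the mean value theorem gives $u\in[e^{\delta/2}s,e^\delta s]$ with $\partial H(u)\le4/\delta$. By Proposition 8, some $\beta\in\{\beta_1,\dots,\beta_k\}$ satisfies
$$\beta^{-1}\,\mathbb E_uI_{\beta,u}(\chi(\omega))\le20/(k\delta).$$
Use this $\beta$ to define $\mathcal P(\cdot)$.

Let $\omega\sim\mathbb P_u$ and $\omega_1,\dots,\omega_m\sim\mathbb P_s$ be independent. Let $\mathcal R$ be the common refinement of the $m$ partitions $\mathcal P(\omega_i)\cup\{V\setminus\Gamma_\alpha(\omega_i)\}$. It has at most $M_0$ parts. The description of the defect as the least density of a removed set shows that
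$$D_\alpha(\mathcal R,\omega)\le\sum_{i=1}^mD_\alpha(\mathcal P(\omega_i),\omega)+\Big\|\Gamma_\alpha(\omega)\setminus\bigcup_{i=1}^m\Gamma_\alpha(\omega_i)\Big\| .$$

By Lemma 9, Cauchy–Schwarz and (8), the sum has expectation at most $\eta$. For the last term, write $x_r(v)=\mathbb P_r(v\in\Gamma_\alpha)$. Its expectation is the average over $v$ of
$$x_u(v)(1-x_s(v))^m\le x_u(v)-x_s(v)+1/m .$$
Hence some realisation $\mathcal Q_s$ of $\mathcal R$ satisfies
$$\mathbb E_uD_\alpha(\mathcal Q_s)\le2\eta+\theta_\alpha(u)-\theta_\alpha(s).$$
The function $D_\alpha(\mathcal Q_s)-\|\Gamma_\alpha\|=-\sum_{P\in\mathcal Q_s}L_\alpha(P)$ is decreasing in the configuration. So $\mathbb E_tD_\alpha(\mathcal Q_s)-\theta_\alpha(t)$ is nonincreasing in $t$. This proves the claim.

**One partition for all times.** The function $\theta_\alpha$ is continuous and nondecreasing, and $\theta_\alpha(0+)=0$ because $1/|V|<\alpha$. For each $j\in\{1,\dots,m\}$ for which this is possible, choose $s_j$ with $\theta_\alpha(s_j)=j\eta$. Let $\mathcal Q$ be the common refinement of $\{V\}$ and the partitions $\mathcal Q_{s_j}$. It has at most $M$ parts, and refining a partition does not increase its defect.

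Given $t$, put $s=e^{-\delta}t$. If $\theta_\alpha(s)\le\eta$, the required bound follows from $D_\alpha\le\|\Gamma_\alpha\|$. Otherwise choose $j\ge1$ with $j\eta<\theta_\alpha(s)\le(j+1)\eta$. Then $s_j$ exists and $s_j<s$, so (9) gives
$$\mathbb E_tD_\alpha(\mathcal Q)\le2\eta+\theta_\alpha(t)-j\eta\le3\eta+\theta_\alpha(t)-\theta_\alpha(s).\qquad∎$$

## 6. Proofs of Theorem 1 and the corollaries

### Proof of Theorem 1

(i) For $t<\tau$ and fixed $\alpha$, we have $\mathbb P_t(\|K_1\|\ge\alpha)\le\theta_{n,\alpha}(t)/\alpha\to0$. Diagonalising over $\alpha\downarrow0$ and $t\uparrow\tau$ gives $\alpha_n^*\to0$ such that the first assertion holds whenever $\alpha_n\ge\alpha_n^*$.

For $t>\tau$, choose $\delta>0$ with $s=e^{-\delta}t>\tau$. If $\alpha_n\to0$, then $\theta_{n,\alpha_n}(s)\ge\theta(s)/2>0$ for large $n$. Apply Theorem 3(a) with $S=V$ and $x=\theta_{n,\alpha_n}(s)$. This gives the second assertion with $c=\delta\theta(s)/4$.

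(ii) In Theorem 3(a), let $n\to\infty$, then $\alpha\downarrow0$, then $\delta\downarrow0$. For regular $t$ we obtain
$$\lim_{\alpha\downarrow0}\limsup_n\ \sup_{S\subseteq V_n}\mathbb E_t\big|\|S\cap\Gamma_\alpha\|-\mathbb E_t\|S\cap\Gamma_\alpha\|\big|=0.\tag{10}$$
For $q_n\equiv1$, Theorem 3(b) with $b=\alpha^2$ gives (10) at every $t$. Taking $S=V_n$ proves (ii).

(iii) Let $\eta=\varepsilon/6$. Choose $\delta\in(0,1)$ with $\theta(t)-\theta(e^{-\delta}t)\le\eta$. Then choose $\alpha\in(0,\varepsilon)$ such that $\liminf_n\theta_{n,\alpha}(r)\ge\theta(r)-\eta$ for $r=t$ and $r=e^{-\delta}t$. Theorem 2 gives partitions $\mathcal Q_n$ with at most $M=M(\alpha,\delta,\eta)$ parts and
$$\limsup_n\mathbb E_tD_\alpha(\mathcal Q_n)\le3\eta .$$

Next choose $\alpha'\le\alpha$ so small that the $\limsup$ in (10), taken at $\alpha'$, is at most $\eta/M$. Put $m_n(P)=\mathbb E_t\|P\cap\Gamma_{\alpha'}\|$. Then $\sum_Pm_n(P)=\theta_{n,\alpha'}(t)$ is within $\eta+o(1)$ of $\theta(t)$. Moreover,
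$$\sum_{P\in\mathcal Q_n}\big|\|P\cap\Gamma_{\alpha'}\|-L_\alpha(P)\big|=D_\alpha(\mathcal Q_n)+\|\Gamma_{\alpha'}\|-\|\Gamma_\alpha\|$$
has expectation at most $4\eta+o(1)$. By the choice of $\alpha'$,
$$\mathbb E_t\sum_P|L_\alpha(P)-m_n(P)|\le5\eta+o(1).\qquad∎$$

### Proof of Corollary 4

On the event $\|K_2\|<\alpha$ we have
$$\big|\|K_1\|-\|\Gamma_\alpha\|\big|\le\alpha.\tag{11}$$
So uniqueness and Theorem 1(ii) imply $\|K_1\|\to\theta(t)$.

Work in $L^2(V)$ with the uniform probability measure. Our matrix is the operator $A$ with kernel $\mathbb P_t(u\leftrightarrow v)$. It has trace $1$ and satisfies
$$\langle h,Ah\rangle=\mathbb E_t\sum_K\langle h,1_K\rangle^2\ge0 .$$

*Suppose that $\lambda_2\to0$.* Take $\varepsilon,\alpha,M,\mathcal Q_n$ as in Theorem 1(iii). Let $f\ge0$ be a unit eigenvector for the top eigenvalue of $A$. For $P\in\mathcal Q_n$, the vector $1_P-\langle f,1_P\rangle f$ is orthogonal to $f$ and has norm at most $1$. Hence
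$$\rho_P:=\max_K\big|\|K\cap P\|-\langle f,1_K\rangle\langle f,1_P\rangle\big|$$
satisfies $\mathbb E_t\rho_P^2\le\lambda_2$.

If there is an $\alpha$-large cluster, let $K^*$ be one that maximises $\langle f,1_K\rangle$. Then $L_\alpha(P)\le\|K^*\cap P\|+2\rho_P$ for every $P$. Summing over $P$ gives
$$\|\Gamma_\alpha\|-\|K^*\|\le D_\alpha(\mathcal Q_n)+2\sum_P\rho_P .$$
If $\|K_2\|\ge\alpha$, the left side is at least $\|K_2\|$. Therefore $\mathbb E_t\|K_2\|\le2\varepsilon+2M\sqrt{\lambda_2}$ for large $n$. Since $\varepsilon$ is arbitrary, $\|K_2\|\to0$.

*Suppose that $\|K_2\|\to0$.* Let $x(v)=\mathbb P_t(v\in\Gamma_\alpha)$. By the min–max principle, $\lambda_2$ is at most the Hilbert–Schmidt norm of the kernel $\mathbb P_t(u\leftrightarrow v)-x(u)x(v)$. This kernel is bounded by $1$ in absolute value, so $\lambda_2^2$ is at most its $L^1$ norm.

Compare both of its terms with $\mathbb P_t(u,v\in\Gamma_\alpha)$, which is at least $x(u)x(v)$ by (F1). This gives
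$$\lambda_2^2\le\alpha+\mathbb P_t(\|K_2\|\ge\alpha)+\operatorname{Var}_t\|\Gamma_\alpha\| .$$
Let $n\to\infty$ and then $\alpha\downarrow0$, using Theorem 1(ii).

*The group case.* We use the multiplicity argument familiar from quasirandom groups [10]. By transitivity, the constant function is a top eigenvector of $A$. The $\lambda_2$-eigenspace within the mean-zero functions is a representation with no nonzero invariant vector, so it has dimension at least $d_n$. Since $A\ge0$ has trace $1$, we get $\lambda_2\le1/d_n$. ∎

### Proof of Corollary 5

(a) Rescale the weights so that $t_n=1$. Every subsequence has a further subsequence with a profile. Along it, $\|K_1\|\to\theta(1)$ in probability, by (11) and the $q=1$ case of Theorem 1(ii). Hence the variance tends to $0$.

(b) As in (a), $\|K_1(t)\|\to\theta(t)$ for every $t$. By (1), $\theta(t)\to1$ as $t\to\infty$, so $\sigma=\inf\{t:\theta(t)\ge x\}$ is finite. The assumption on $x$ gives $\theta<x$ before $\sigma$ and $\theta>x$ after $\sigma$. Thus $T_n(x)\to\sigma$ in probability.

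The configuration at time $kt$ has the law of a union of $k$ independent configurations at time $t$. Hence
$$\mathbb P(T_n(x)>kt)\le\mathbb P(T_n(x)>t)^k .$$
Taking $t=\sigma+1$ gives uniform exponential tails for large $n$, and therefore convergence in $L^2$. The integral statement follows by bounded convergence and the subsequence principle.

(c) Let $N\to\infty$ and $k=\lfloor\log N\rfloor$. A *block* is a path whose edges have weight $N$. Start with a vertex $o$ and attach the following.

- For each $a\in\{1,3\}$, attach $k$ blocks of $N^3$ vertices. Each is joined to $o$ by its own path of $N$ edges of weight $(\log N)/a$.
- Attach one block of $N^2$ vertices by a single edge $e^*$ of weight $1$.

With high probability, all block edges are open by time $o(1)$. For fixed $\eta\in(0,1)$, a connecting path of type $a$ becomes completely open during $[a(1-\eta),a(1+\eta)]$, except with probability at most $N^{-\eta}+e^{-N^\eta}$. A union bound covers all $2k$ paths.

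It follows that $\|K_1(t)\|$ tends to $0$, $1/2$ and $1$ on $(0,1)$, $(1,3)$ and $(3,\infty)$ respectively. Every cluster avoiding $o$ has at most $N^3+N=o(|V|)$ vertices at all times. Hence (1) holds.

For fixed $t\in(1,3)$, with high probability
$$|K_1(t)|=kN^3+N^2\,1\{e^*\text{ open}\}+O(kN),\qquad\text{while}\qquad|V|/2=kN^3+N^2/2+O(kN).$$
Thus $\mathbb P(T(1/2)\le t)\to1-e^{-t}$ for $1<t<3$, and the variance stays bounded away from $0$. ∎

## 7. Sharpness and limitations

**The exponent in Theorem 1(i) has the best possible order.** Join a central vertex by edges of weight $1$ to $2j$ equal paths whose edges have very large weights, and let $j\to\infty$. The profile is $1-e^{-t}$. With probability $e^{-2jt}$ all the central edges are closed, and then $\|K_1\|<1/j$.

**Subsequences are necessary, also in [1, Proposition 1].** Let $j(n)\le4+\log n$ take each integer value $j\ge4$ infinitely often. Take a clique on $n$ vertices with weights $1/(3n)$ and a clique on $m=\lceil n/j(n)\rceil$ vertices with weights $1/(2m)$. Join them by one edge. Aldous's hypothesis holds with $t_1=1$ and $t_2=4$.

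Let $\alpha_n\downarrow0$ with $\alpha_n\ge1/\log n$. Along $\{n:j(n)=j\}$, the Erdős–Rényi theorem gives $T_n(\alpha_n)\to2$ and $T_n(j^{-1/2})\ge3-o(1)$ in probability. Choose $n_j$ increasing fast with $j(n_j)=j$, and put $\alpha'_n=j^{-1/2}$ for $n_j\le n<n_{j+1}$. Then $\alpha'_n\downarrow0$ more slowly than $\alpha_n$, but $T_{n_j}(\alpha'_{n_j})-T_{n_j}(\alpha_{n_j})\ge1/2$ with high probability. So no single deterministic centring works for all sufficiently slow sequences. Easo [7] identifies a related obstruction for transitive graphs.

**Jumps.** For large $q$, Theorem 1(ii) can fail at a jump of $\theta$, because ordered and disordered phases can coexist there [13]. I do not know whether the term $\theta_\alpha(t)-\theta_\alpha(e^{-\delta}t)$ can be removed from Theorem 2. Accordingly, Corollary 4 makes no claim at jumps, whereas [9] covers every supercritical parameter in its setting.

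**The number of parts.** The proof gives a tower-type bound on $M$, which I do not claim is optimal.
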